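\documentclass[10pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\allowdisplaybreaks

\title{Equivariant Euler characteristics and Betti numbers\\ of strata of $k$-differentials}
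\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the alternating sum of the Betti numbers of every stratum of $k$-differentials. The formula also records the action of the permutations of the zeros and poles, and it allows coefficients in any symplectic local system. We then show that, for fixed $k$, a stratum of holomorphic $k$-differentials of large genus $g$ with unlabelled zeros has total Betti number $(2g)!\,e^{O(g)}$, uniformly in the signature. In particular, almost all of its cohomology is non-tautological.
\end{abstract}

\section{Introduction}

Harer and Zagier \cite{HZ} computed two Euler characteristics of the moduli space of curves. One is the orbifold Euler characteristic $\chi$, a rational number. The other is the alternating sum $\mathsf e$ of the Betti numbers, and it is the growth of this integer that shows how little of the cohomology is tautological. Gorsky \cite{Gor} later found the $S_n$-equivariant refinement of $\mathsf e(\cM_{g,n})$.

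The same questions arise for strata of differentials. Let $k\geq0$, $n\geq1$, and let $m=(m_1,\dots,m_n)\in\Z^n$ have sum $k(2g-2)$. Throughout we write
\[
r=2g-2+n,\qquad a_i=m_i+k,\qquad\text{so that}\qquad \sum_{i=1}^n a_i=kr,
\]
and we assume $r>0$. The projectivized stratum of signature $m$ is the closed substack
\[
\cH^k_g(m)=\Big\{(C,x_1,\dots,x_n)\in\cM_{g,n}\ :\ K_C^{\otimes k}\cong\mathcal O_C\big(\textstyle\sum m_ix_i\big)\Big\}.
\]
The group $\Aut(m)\subset S_n$ of permutations preserving $m$ acts on it. For holomorphic abelian differentials, the components were classified in \cite{KZ}, and the strata of genus three were described in \cite{LM}. Chen, Devkota, Grushevsky and M\"oller \cite{CDGM} constructed non-trivial and non-tautological classes on various strata from the boundary of the multi-scale compactification. See \cite{CY} for a survey.

The orbifold Euler characteristic of $\cH^k_g(m)$ was expressed by intersection numbers in \cite{CMZ,CMS}, and the minimal abelian strata were treated in \cite{CSS}. Recently, Costantini, Giacchetto, M\"oller, Sauvaget and Schmitt \cite{CGMSS} obtained a closed formula for all strata, together with its large genus asymptotics. These results weight each curve by the inverse order of its automorphism group, so they do not give the alternating sum of the Betti numbers. To our knowledge, neither this sum nor the size of the cohomology has been determined in general. This paper gives the first exactly, and the second up to an exponential factor.

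Let $\varsigma(z)=e^{z/2}-e^{-z/2}$ and $\cS(z)=\varsigma(z)/z$. Our first result is a sum over the following finite set.

\begin{definition}\label{def:sector}
Suppose that $\sigma\in\Aut(m)$ has $p$ cycles, of lengths $\ell_1,\dots,\ell_p$, and let $A_1,\dots,A_p$ be the values taken by the $a_i$ on these cycles. A \emph{sector} $\bs$ of $\sigma$ consists of integers $d\geq1$, $h\geq0$, $q\geq p$ and residues $j,c_1,\dots,c_q\in\Z/d$. We put $r'=2h-2+q$, and for $i>p$ we put $A_i=k$ and $\ell_i=\gcd(c_i,d)$. We require $\gcd(c_i,d)=\ell_i$ for $i\leq p$, $c_i\neq0$ for $i>p$, and
\begin{equation}\label{eq:sector}
\sum_{i=1}^q c_i\equiv0,\qquad jc_i\equiv A_i\ell_i\pmod d\quad(1\leq i\leq q),\qquad dr'=2g-2+\sum_{i=1}^q\ell_i.
\end{equation}
With $\mu$ the M\"obius function, the \emph{weight} of $\bs$ is
\[
w(\bs)=\frac{(-1)^{q-1}(r'-1)!\,\ell_1\cdots\ell_p}{d\,(q-p)!}
\sum_{b\,|\gcd(\ell_1,\dots,\ell_q)}\frac{\mu(b)}{b^{2h}}\,
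[z^{2h}]\frac{\prod_{i=1}^q\cS(A_i\ell_iz)}{\cS\big(\gcd(bj,d)z\big)^2\,\cS(kdz)^{r'}}.
\]
\end{definition}

\noindent An algebraic representation $V$ of $\mathrm{Sp}_{2g}(\mathbb C)$ defines a local system $\V$ on $\cM_{g,n}$ through the monodromy on $H^1(C)$.

\begin{theorem}\label{thm:1}
For every stratum $\cH=\cH^k_g(m)$, every $\sigma\in\Aut(m)$ and every $V$,
\[
\sum_i(-1)^i\tr\big(\sigma\,|\,H^i_c(\cH,\V)\big)=\sum_{\bs}w(\bs)\tr_V(\bs).
\]
The sum is over the sectors of $\sigma$ of non-zero weight, and $\tr_V(\bs)$ is the character of $V$ at an element with characteristic polynomial $(1-t)^2(1-t^d)^{r'}/\prod_{i=1}^q(1-t^{\ell_i})$. In particular, $\mathsf e(\cH)$ is the sum of the weights of the sectors of the identity.
\end{theorem}

\noindent For $k\geq1$ the same formula holds without compact supports. The case $k=0$ is that of double ramification loci, and $k=0$, $m=0$ is the case of \cite{HZ,Gor}.

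Our second result describes the genus dependence. Fix $k\geq1$ and $P\geq0$. We call $m$ \emph{moderate} if $m_i>-k$ for all $i$, and $m_i\leq0$ for at most $P$ indices. For $P=0$ these are the signatures of holomorphic $k$-differentials. All constants below depend only on $k$ and $P$.

\begin{theorem}\label{thm:2}
There is a constant $\Lambda$ with the following property. Let $m$ be moderate, $\cH=\cH^k_g(m)$, and let $W$ be an irreducible representation of a subgroup $G\subset\Aut(m)$. As $g\to\infty$, uniformly in $m,G,V,W$,
\[
\sum_i(-1)^i\dim\mathrm{Hom}_G\big(W,H^i(\cH,\V)\big)=\frac{\dim V\dim W}{|G|}\,\chi(\cH)\Big(1+O\Big(\frac{\Lambda^g}{g!}\Big)\Big).
\]
In particular,
\begin{equation}\label{eq:asym}
|G|\,\mathsf e(\cH/G)\sim\chi(\cH)\sim\frac{2\,(r-1)!\,k^r}{a_1\cdots a_n}\cdot
\begin{cases}
\dfrac{(-1)^n}{r\log^2r},&k=1,\\[10pt]
\dfrac{(-1)^{n-1}}{\Gamma(1-1/k)\,r^{1/k}\log r},&k\geq2.
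\end{cases}
\end{equation}
\end{theorem}

\noindent Thus, in large genus, every irreducible representation of $\Aut(m)$ occurs in the cohomology of every non-zero $\V$. Together with a matching upper bound, this gives the size of the cohomology.

\begin{theorem}\label{thm:3}
There are constants $\Lambda$ and $g_0$ such that for $g\geq g_0$, every moderate $m$ and every subgroup $G\subset\Aut(m)$,
\[
\Lambda^{-g}\,\frac{r!}{|G|}\ \leq\ \dim H^*\big(\cH^k_g(m)/G,\mathbb Q\big)\ \leq\ \Lambda^{g}\,\frac{r!}{|G|}.
\]
The lower bound already holds for the degrees congruent modulo $2$ to $n$ if $k=1$, and to $n-1$ if $k\geq2$. For $G=\Aut(m)$ the total Betti number is $(2g)!\,e^{O(g)}$. For every $G$, the polynomials in the $\kappa$- and $\psi$-classes account for a proportion at most $\Lambda^g/(2g)!$ of the cohomology.
\end{theorem}

\noindent The three theorems extend to the loci of primitive $k$-differentials, see Remark \ref{rem:primitive}. We do not separate the even and odd spin components, and we do not make $g_0$ explicit.

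Our computation of the orbifold term parallels the work of Wang and Yang on leaky Hurwitz numbers \cite[Section 5.2]{WY}, whose positivity argument gives the sign in \eqref{eq:positive}. They observe that in maximal genus only the part of a connected KP correlator that is linear in the fermionic two-point function survives. This part collapses to a product over the marked points, and an integral of $\prod_i\big((1-u)^{a_i}-(-u)^{a_i}\big)$ then gives its sign. Here the Euler characteristic is a first derivative of a family of KP free energies, so it is linear in the same sense. It collapses to the same product, with $k$ in the role of the leakiness. This leads to the orbifold formula and asymptotics of \cite{CGMSS}. We claim no novelty for these (Propositions \ref{prop:orb} and \ref{prop:asym}), and include short proofs of the forms that we need. The sum over automorphisms follows the plan of \cite{HZ,Gor}. The new feature is that automorphisms change the leakiness, so that even the answer for $k=1$ involves $k$-differentials of unbounded order.

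The paper is arranged as follows. Section \ref{sec:prelim} recalls Euler calculus and the semi-infinite wedge. Section \ref{sec:bosons} computes the orbifold Euler characteristics. Theorem \ref{thm:1} is proved in Section \ref{sec:equiv}, and Theorems \ref{thm:2} and \ref{thm:3} in Section \ref{sec:genus}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Strata and Euler calculus}

We call the $a_i$ the \emph{logarithmic orders}, and also write $\cH^k_g[a]$ for $\cH^k_g(m)$. For $k\geq1$, each component of a stratum is a smooth orbifold of dimension $r$ or $r-1$, with local coordinates given by periods up to scale \cite{BCGGM}. Representations of $\mathrm{Sp}_{2g}$ and of $\Aut(m)$ are self-dual. So by Poincar\'e duality, $H^*$ and $H^*_c$ have the same equivariant Euler characteristics and the same total dimensions.

For a constructible function $f$ on a separated Deligne--Mumford stack $\mathcal X$ of finite type over $\mathbb C$, let $\int_{\mathcal X}f$ be the integral of $f(x)/|\Aut(x)|$ over the coarse space with respect to the Euler characteristic. Then $\chi(\mathcal X)=\int_{\mathcal X}1$. For a morphism $\mathcal X\to\mathcal Y$ we have Fubini's formula $\chi(\mathcal X)=\int_{\mathcal Y}\chi(\mathcal X_y)$. The orbifold formula of Harer and Zagier \cite{HZ} reads
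\begin{equation}\label{eq:HZ}
\chi(\cM_{g,n})=(-1)^{r-1}(r-1)!\,[z^{2g}]\,\cS(z)^{-2}.
\end{equation}

For $\sigma\in\Aut(m)$, let $\cI_\sigma$ be the stack of triples $(C,x,\phi)$ with $(C,x)\in\cH=\cH^k_g(m)$, $\phi\in\Aut(C)$ and $\phi(x_i)=x_{\sigma(i)}$.

\begin{lemma}\label{lem:trace}
We have $\sum_i(-1)^i\tr(\sigma\,|\,H^i_c(\cH,\V))=\int_{\cI_\sigma}\tr(\phi\,|\,V)$.
\end{lemma}

\begin{proof}
If a finite cyclic group $\langle\sigma\rangle$ acts on a complex variety $X$ and compatibly on a constructible sheaf $\mathcal F$ of complex vector spaces, then the alternating trace of $\sigma$ on $H^*_c(X,\mathcal F)$ is $\int_{X^\sigma}\tr(\sigma\,|\,\mathcal F_x)$, see \cite{Ver}. Apply this to the coarse space of $\cH$ and the direct image of $\V$, whose stalk at $(C,x)$ is $V^{\Aut(C,x)}$. This point is fixed exactly when the fibre of $\cI_\sigma$ over it is non-empty. The fibre is then a coset of $\Aut(C,x)$, and the trace on the invariants is the average of $\tr(\phi\,|\,V)$ over the coset.
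\end{proof}

\subsection{Semi-infinite wedge formalism}

We use the notation of \cite{OP,WY}. The charge zero Fock space has a basis $|\lambda\rangle$ indexed by partitions. The bosons $\alpha_a$ and the operators $\cE_b(z)$ satisfy
\begin{equation}\label{eq:comm}
[\alpha_a,\cE_b(z)]=\varsigma(az)\,\cE_{a+b}(z),\qquad
\langle\cE_b(z)\rangle=\frac{\delta_{b,0}}{\varsigma(z)},
\end{equation}
and, with $c(\square)$ the content of a box,
\begin{equation}\label{eq:eigen}
\cE_0(z)|\lambda\rangle=\Big(\frac1{\varsigma(z)}+\varsigma(z)\sum_{\square\in\lambda}e^{zc(\square)}\Big)|\lambda\rangle.
\end{equation}
Put $\Gamma_\pm(\mathbf u)=\exp\big(\sum_{a\geq1}u_a\alpha_{\pm a}/a\big)$. Then $\Gamma_-(\mathbf u)|0\rangle=\sum_\lambda s_\lambda(\mathbf u)|\lambda\rangle$, where the $u_a$ are the power sums. We will use the KP tau-functions
\[
\tau_N=\sum_\lambda s_\lambda(\mathbf u)s_\lambda(\mathbf v)\prod_{\square\in\lambda}\big(1+\hbar c(\square)\big)^N.
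\]
For $\gamma\in S_D$, let $|\gamma|$ be $D$ minus the number of cycles of $\gamma$. By Jucys' theorem \cite{Juc}, $\sum_\gamma\hbar^{|\gamma|}\gamma$ acts in the representation $\lambda$ by $\prod_\square(1+\hbar c(\square))$. Hence, for $N\in\Z_{\geq0}$, Frobenius' formula gives
\begin{equation}\label{eq:logtau}
\log\tau_N=\sum_{D\geq1}\frac1{D!}\sum u_\beta v_{\beta'}\hbar^{|\gamma_1|+\cdots+|\gamma_N|}.
\end{equation}
The inner sum is over transitive tuples in $S_D$ with $\beta\beta'\gamma_1\cdots\gamma_N=1$, and the monomials $u_\beta,v_{\beta'}$ record the cycle types.

\section{Orbifold Euler characteristics via bosons}\label{sec:bosons}

In this section we derive the formula of \cite{CGMSS} in the following form, by induction on $k$.

\begin{proposition}\label{prop:orb}
For all $k\geq0$, we have $\chi(\cH^k_g[a])=X^k_g[a]$, where
\[
X^k_g[a]:=(-1)^{r-1}(r-1)!\,[z^{2g}]\frac{\prod_{i=1}^n\cS(a_iz)}{\cS(z)^2\,\cS(kz)^r}.
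\]
\end{proposition}

\subsection{Calculating the case of leakiness zero}

We use the stratification by Hurwitz spaces described in the introduction of \cite{BN}. The relation between $\sum_\gamma\hbar^{|\gamma|}\gamma$ and Euler characteristics of Hurwitz spaces goes back to \cite{CMR}.

\begin{lemma}\label{lem:zero}
Proposition \ref{prop:orb} holds for $k=0$.
\end{lemma}

\begin{proof}
If $g=0$ or $m=0$, this is \eqref{eq:HZ}. Adding a marked point of order $0$ multiplies both sides by $-r$. So we may assume that no $m_i$ vanishes. Let $m^+$ and $m^-$ be the partitions formed by the orders of the zeros and of the poles.

A point of $\cH^0_g(m)$ is a cover $C\to\mathbb P^1$, up to scaling, with labelled profiles $m^\pm$ over $0,\infty$. Its total ramification over $\mathbb C^*$ is $r>0$. Let $T(N)=[u_{m^+}v_{m^-}\hbar^r]\log\tau_N$, a polynomial in $N$. Let $T_b$ be the part of $T(b)$ coming from the tuples in \eqref{eq:logtau} with all $\gamma_i\neq1$. Then $T(N)=\sum_{b\geq1}\binom NbT_b$.

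Consider the covers with exactly $b$ branch points in $\mathbb C^*$. Ordering these points gives a map to $\cM_{0,b+2}$, whose fibres have orbifold cardinality $|\Aut(m)|\,T_b$. Since $\chi(\cM_{0,b+2})/b!=(-1)^{b-1}/b$, we get
\[
\chi(\cH^0_g(m))=|\Aut(m)|\sum_{b\geq1}\frac{(-1)^{b-1}}bT_b=|\Aut(m)|\,T'(0).
\]

Now $[\hbar^r]\log(1+\hbar c)=(-1)^{r-1}(r-1)!\,[z^r]e^{zc}$. By \eqref{eq:eigen}, the derivative at $N=0$ is therefore linear in $\cE_0(z)$:
\[
T'(0)=(-1)^{r-1}(r-1)!\,[z^ru_{m^+}v_{m^-}]\,\frac{\langle\Gamma_+(\mathbf u)\,\cE_0(z)\,\Gamma_-(\mathbf v)\rangle}{\varsigma(z)\,\tau_0}.
\]
We have $\langle\Gamma_+\cE_0\Gamma_-\rangle/\tau_0=\langle\Gamma_-^{-1}\Gamma_+\cE_0\Gamma_+^{-1}\Gamma_-\rangle$. Expanding the two conjugations by \eqref{eq:comm}, we find that the coefficient of $u_{m^+}v_{m^-}$ in this expectation value is
\[
\frac1{|\Aut(m)|\,\varsigma(z)}\prod_{i=1}^n\frac{\varsigma(m_iz)}{m_i}.
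\]
Since $r-(n-2)=2g$, the lemma follows.
\end{proof}

\subsection{Dependence on the leakiness}

\begin{lemma}\label{lem:RR}
For $k\geq1$, we have
\[
\chi(\cH^k_g[a])=\delta_{n,1}\,\chi(\cM_{g,1})+(-1)^n\sum_{l\geq1}\frac1{l!}\sum_{\substack{\nu_1,\dots,\nu_l\geq1\\ \nu_1+\cdots+\nu_l=r}}\chi\big(\cH^{k-1}_g[a,k-1-\nu_1,\dots,k-1-\nu_l]\big).
\]
\end{lemma}

\begin{proof}
For $(C,x)\in\cM_{g,n}$ and a line bundle $L$ on $C$, let
\[
\Delta(L)=\sum_{I\subset\{1,\dots,n\}}(-1)^{|I|}h^0\Big(L\big(-\textstyle\sum_{i\in I}x_i\big)\Big).
\]
By inclusion-exclusion, this is the Euler characteristic of the set of divisors in $|L|$ that avoid all $x_i$. Put $L'=K_C\otimes L^{-1}(\sum_ix_i)$. Riemann--Roch matches the term $I$ of $\Delta(L)$ with the term $I^c$ of $\Delta(L')$, and gives
\[
\Delta(L)-(-1)^n\Delta(L')=\sum_I(-1)^{|I|}(\deg L-|I|+1-g)=\delta_{n,1}.
\]
Take $L=K_C^{\otimes k}(-\sum m_ix_i)$. It has degree $0$, so $\Delta(L)$ is the indicator function of $\cH^k_g[a]$. The bundle $L'$ has degree $r$, and $\sum\nu_jy_j$ lies in $|L'|$ exactly when
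\[
K_C^{\otimes(k-1)}\cong\mathcal O_C\Big(\sum(m_i+1)x_i-\sum\nu_jy_j\Big).
\]
Integrate over $\cM_{g,n}$ and sort these divisors by the number $l$ of points in their support.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:orb}]
By Lemma \ref{lem:zero}, it suffices to show that the numbers $X^k_g[a]$ satisfy the recursion of Lemma \ref{lem:RR}. Let $R$ be its second term, with $X$ in place of $\chi$. Since $n\equiv r\pmod2$, the binomial series gives
\[
R=-(r-1)!\,[t^rz^{2g}]\,\frac{\prod_i\cS(a_iz)}{\cS(z)^2}\Big(\sum_{\nu\geq0}t^\nu\cS\big((k-1-\nu)z\big)\Big)^{-r}.
\]
Put $\epsilon=1/(1-t)$. As $\cS(z)=\int_{-1/2}^{1/2}e^{zy}dy$, the sum over $\nu$ equals $\epsilon B$, where
\[
B=\int_{-1/2}^{1/2}\frac{e^{kzy}\,dy}{1+\epsilon(e^{zy}-1)}=1+O(z^2).
\]
The coefficient of $z^i$ in $B$ is a polynomial in $\epsilon$ of degree at most $i$. So we can write
\[
[z^{2g}]\frac{\prod_i\cS(a_iz)}{\cS(z)^2B^r}=\sum_{i=0}^{2g}Q_i\epsilon^i.
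\]
The coefficient $[t^r]\epsilon^{i-r}$ is $(-1)^r$ for $i=0$, is $0$ for $1\leq i\leq r$, and is $1$ for $i=r+1$. Moreover $2g\leq r$ unless $n=1$, in which case $2g=r+1$. Since $B=\cS(kz)$ at $\epsilon=0$, we obtain
\[
R=X^k_g[a]-\delta_{n,1}(r-1)!\,Q_{2g}.
\]
Suppose that $n=1$. Only the powers of $v=\epsilon z$ in $B$ contribute to $Q_{2g}$. They add up to $u/v$, where $u=\log\frac{1+v/2}{1-v/2}$. From $v=2\tanh(u/2)$ we get $dv/v^2=du/\varsigma(u)^2$, so
\[
Q_{2g}=\Res_{v=0}\frac{dv}{v^2u^r}=[u^{2g}]\,\cS(u)^{-2}.
\]
By \eqref{eq:HZ}, $(r-1)!\,Q_{2g}=\chi(\cM_{g,1})$, as required.
\end{proof}

\section{Equivariant Euler characteristics of strata}\label{sec:equiv}

We now show that the weights of Definition \ref{def:sector} are the orbifold Euler characteristics of pieces of $\cI_\sigma$.

\subsection{The sectors}

\begin{lemma}\label{lem:finite}
Every sector satisfies $r'\geq1$, $d\leq6r$, $dr'\leq8r$ and $\sum_{i=1}^qA_i\ell_i=kdr'$. In particular, there are finitely many sectors. If $d\geq2$, then $2h\leq g+1$.
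\end{lemma}

\begin{proof}
The last equation of \eqref{eq:sector} says $dr'=r+\sum_{i>p}\ell_i$. This gives $r'\geq1$ and the formula for $\sum A_i\ell_i$. It also gives
\[
0<\frac rd=2h-2+p+\sum_{i>p}\Big(1-\frac{\ell_i}d\Big),
\]
where $p\geq1$ and each $d/\ell_i$ in the sum is an integer greater than $1$. The least positive number of this form is $-1+\frac12+\frac23$, so $d\leq6r$. Since $q-p\leq r'+1$, we have $dr'\leq r+(r'+1)d/2$, and hence $dr'\leq2r+d\leq8r$. The last claim follows from $2g-2=d(2h-2)+\sum_i(d-\ell_i)\geq d(2h-2)$.
\end{proof}

Let $(C,x,\phi)\in\cI_\sigma$. Let $d$ be the order of $\phi$, and $h$ the genus of $C'=C/\langle\phi\rangle$. Let $y_1,\dots,y_p\in C'$ be the images of the cycles of marked points, and choose an ordering $y_{p+1},\dots,y_q$ of the remaining branch points. Over $U=C'\setminus\{y_1,\dots,y_q\}$, the cover has a surjective monodromy
\[
\rho:H_1(U,\Z)\to\Z/d,
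\]
normalized so that a lift of a loop $\gamma$ starting at a point ends at the image of this point under $\phi^{\rho(\gamma)}$. Put $c_i=\rho(\gamma_i)$, where $\gamma_i$ is a small positive loop around $y_i$. Then $\sum c_i=0$, the fibre over $y_i$ has $\gcd(c_i,d)=\ell_i$ points, and the last equation of \eqref{eq:sector} is the Riemann--Hurwitz formula.

The $k$-differential $\omega$ with divisor $\sum m_ix_i$ is unique up to a scalar. Hence $\phi^*\omega=\zeta^j\omega$ for a unique $j\in\Z/d$, where $\zeta=e^{2\pi\ii/d}$. It descends to a multivalued holomorphic $k$-differential $\omega'$ on $U$ without zeros, which is multiplied by $\zeta^{j\rho(\gamma)}$ along $\gamma$. The ramification index over $y_i$ is $d/\ell_i$, so in a coordinate $\xi$ centred at $y_i$,
\begin{equation}\label{eq:local}
\omega'=(\text{holomorphic unit})\cdot\xi^{A_i\ell_i/d}\Big(\frac{d\xi}\xi\Big)^k.
\end{equation}
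Comparing the multipliers along $\gamma_i$ gives $jc_i\equiv A_i\ell_i$. We have thus attached a sector to the triple and the ordering. Let $\widetilde\cI_\bs$ be the stack of triples with an ordering whose sector is $\bs$.

\subsection{Proof of the trace formula}

\begin{proposition}\label{prop:weight}
For every sector $\bs$, we have $\chi(\widetilde\cI_\bs)=(q-p)!\,w(\bs)$.
\end{proposition}

\begin{proof}
Fix $(C',y)\in\cM_{h,q}$. Call a homomorphism $\rho:H_1(U,\Z)\to\Z/d$ \emph{admissible} if $\rho(\gamma_i)=c_i$ for all $i$, and if there is an $\omega'$ as above with multipliers $\zeta^{j\rho}$ and local forms \eqref{eq:local}.

A surjective admissible $\rho$ defines a connected cyclic cover $(C,\phi)$, which has genus $g$ by \eqref{eq:sector}. The pull-back of $\omega'$ is single-valued. It has logarithmic order $A_i$ over $y_i$, and no other zeros or poles. There are $\ell_1\cdots\ell_p$ ways to label the marked points compatibly with $\sigma$, and $(C,\phi)$ has $d$ automorphisms over $C'$. So the fibre of $\widetilde\cI_\bs\to\cM_{h,q}$ has orbifold cardinality $\ell_1\cdots\ell_p/d$ times the number of surjective admissible $\rho$. By M\"obius inversion, this number is
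\[
\sum_{b\,|\gcd(\ell_1,\dots,\ell_q)}\mu(b)N_b,
\]
where $N_b$ counts the admissible $\rho$ with values in $b(\Z/d)$.

Let $\eta=d/\gcd(bj,d)$, which is the order of the subgroup $jb(\Z/d)$. This subgroup contains $A_i\ell_i\equiv jc_i$, so the numbers $a_i'=\eta A_i\ell_i/d$ are integers. Their sum is $k\eta r'$ by Lemma \ref{lem:finite}. If $N_b\neq0$, then $(\omega')^\eta$ is a single-valued $k\eta$-differential with logarithmic orders $a_i'$. Thus $(C',y)\in\cH^{k\eta}_h[a']$.

Conversely, let $(C',y)$ lie in this stratum. The $k\eta$-differential is unique up to a scalar. Its $\eta$-th root satisfies \eqref{eq:local}, and has multipliers $\zeta^\lambda$ for a well-defined homomorphism
\[
\lambda:H_1(U,\Z)\to jb(\Z/d),\qquad\lambda(\gamma_i)=jc_i.
\]
A homomorphism $\rho$ with values in $b(\Z/d)$ and $\rho(\gamma_i)=c_i$ is then admissible exactly when $j\rho=\lambda$. The group $H_1(U,\Z)$ is generated by the $\gamma_i$ and $2h$ further classes, with the single relation $\sum\gamma_i=0$. Multiplication by $j$ maps $b(\Z/d)$ onto $jb(\Z/d)$, with kernel of order $d/(b\eta)$. Hence $N_b=(d/(b\eta))^{2h}$ on $\cH^{k\eta}_h[a']$, and $N_b=0$ elsewhere.

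By Proposition \ref{prop:orb} and the substitution $z\mapsto (d/\eta)z$,
\[
\int_{\cM_{h,q}}N_b=\Big(\frac d{b\eta}\Big)^{2h}X^{k\eta}_h[a']
=\frac{(-1)^{q-1}(r'-1)!}{b^{2h}}\,[z^{2h}]\frac{\prod_{i=1}^q\cS(A_i\ell_iz)}{\cS\big(\gcd(bj,d)z\big)^2\,\cS(kdz)^{r'}}.
\]
Fubini's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The group $\langle\phi\rangle$ acts freely on the preimage of $U$, and $\chi(U)=-r'$. So in its representation ring,
\[
[H^1(C)]=2+r'\,\big[\mathbb C[\Z/d]\big]-\sum_{i=1}^q\big[\mathbb C[\Z/\ell_i]\big].
\]
This gives the stated characteristic polynomial of $\phi$ whenever $\widetilde\cI_\bs$ is non-empty, and in particular whenever $w(\bs)\neq0$. Each triple has $(q-p)!$ orderings. The theorem now follows from Lemma \ref{lem:trace} and Proposition \ref{prop:weight}.
\end{proof}

For the minimal abelian strata the congruences can be solved. Let $\varphi$ be Euler's function.

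\begin{corollary}
For $g\geq1$, we have
\[
\mathsf e\big(\cH^1_g(2g-2)\big)=\sum\frac{\varphi(d)}d\,\frac{(-1)^s(2h-2+s)!}{s!}\,[z^{2h}]\frac{\cS((2g-1)z)\prod_{i=1}^s\cS(l_iz)}{\cS(z)^2\,\cS(dz)^{2h-1+s}}.
\]
The sum is over $d\geq1$ prime to $2g-1$, over $h,s\geq0$, and over ordered tuples of divisors $l_i<d$ of $d$ with $d(2h-1+s)=2g-1+l_1+\cdots+l_s$.
\end{corollary}

\begin{proof}
Here $p=\ell_1=1$, so $c_1$ is a unit. If a prime divides both $j$ and $d$, then for $i>1$ it divides $\ell_i\equiv jc_i$, and hence $c_i$. It then divides $c_1$, which is impossible. So $j$ is a unit, and so is $2g-1\equiv jc_1$. Each of the $\varphi(d)$ units $j$ determines all $c_i$, and the first condition of \eqref{eq:sector} follows from the last.
\end{proof}

\begin{example}
For $g=1,\dots,5$ the corollary gives $1,1,2,0,-60$. For $g=2$, the orders $d=1,2,4,5,8,10$ contribute
\[
-\tfrac1{40}-\tfrac1{40}-\tfrac14+\tfrac25+\tfrac12+\tfrac25=1,
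\]
as they must, since the coarse space is $\cM_{0,6}/S_5$. For $g=5$, the orders $d=1,2,4,5,8,10,11,20,22$ contribute
\[
-\tfrac{4671}{88}-\tfrac{3467}{440}+\tfrac{27}{20}-1-\tfrac12-\tfrac15+\tfrac5{11}+\tfrac25+\tfrac5{11}=-60.
\]
The first term is the orbifold value listed in \cite{CMZ}. Since $\cH^1_5(8)$ has three components \cite{KZ}, its odd Betti numbers add up to at least $63$.
\end{example}

\section{The genus dependence of the cohomology}\label{sec:genus}

In this section $k\geq1$ and $m$ is moderate. Then $a_i\geq1$ and $n\leq k(2g-2+P)$, so $r=O(g)$. The constant $\Lambda$ may change from line to line.

\subsection{The main term}

\begin{proposition}\label{prop:asym}
The second equivalence in \eqref{eq:asym} holds uniformly in $m$. For $k=1$ and every $g\geq1$, we have
\begin{equation}\label{eq:positive}
(-1)^n\chi(\cH^1_g(m))=\frac{2\,(r-1)!}{a_1\cdots a_n}\int_0^{1/2}\frac{\prod_{i=1}^n\big((1-u)^{a_i}-(-u)^{a_i}\big)}{\pi^2+\log^2\frac{1-u}u}\,du>0.
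\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:orb}, $\chi(\cH)=(-1)^{n-1}(r-1)!\,k^rJ/\prod a_i$, where
\[
J=\Res_{z=0}\frac{F\,dz}{z\,\varsigma(z)^2},\qquad
F=\frac{\prod_i\varsigma(a_iz)}{\varsigma(kz)^r}=\frac{\prod_i(1-t^{a_i})}{(1-t^k)^r},\qquad t=e^{-z}.
\]
Let $\theta=\pi/k$. The function $F/(z\varsigma(z)^2)$ is odd, and real on the real axis. In the strip $|\mathrm{Im}\,z|\leq\theta$ it decays exponentially and has no pole other than $0$. Move the contour to the boundary of the strip and use the two symmetries. With $t=ye^{-\ii\theta}$, we get
\begin{equation}\label{eq:J}
J=-\frac2\pi\,\mathrm{Im}\int_0^1\frac{e^{-\ii\theta}F\,dy}{(1-t)^2\,(\log(1/y)+\ii\theta)},\qquad F=\frac{\prod_i(1-t^{a_i})}{(1+y^k)^r}.
\end{equation}
For $k=1$ this is
\begin{equation}\label{eq:J1}
J=-2\int_0^1\frac{F\,dy}{(1+y)^2(\pi^2+\log^2y)},
\end{equation}
and the substitution $u=y/(1+y)$ gives \eqref{eq:positive}.

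For the asymptotics, take any sequence of moderate signatures with $g\to\infty$, and put $y=r^{-1/k}v$. For fixed $v$ we have $\sum_i|t|^{a_i}\leq Py+ny^{k+1}\to0$. Therefore $F\to e^{-v^k}$.

To dominate the integrand, note that $|1-t^a|\leq(1+y^{k+1})^{a/(k+1)}$ for $a\geq k+1$. As $\sum a_i=kr$, it follows that
\[
|F|\leq2^P\Big(\frac{(1+y^{k+1})^{k/(k+1)}}{1+y^k}\Big)^r\leq2^Pe^{-cry^k}=2^Pe^{-cv^k}
\]
for some $c=c(k)>0$. Indeed, the fraction is less than $1$ on $(0,1]$ and equals $1-y^k+O(y^{k+1})$ near $0$. Moreover, $|1-t|$ is bounded below, and
\[
\frac{k^{-1}\log r}{|\log(1/y)+\ii\theta|}\leq1+\frac{|\log v|}\theta,
\]
where the left side tends to $1$ for fixed $v$. Dominated convergence in \eqref{eq:J1} gives $J\sim-2/(r\log^2r)$ for $k=1$. For $k\geq2$, dominated convergence in \eqref{eq:J} gives
\[
J\sim\frac{2\sin\theta}\pi\cdot\frac{k\,\Gamma(1+1/k)}{r^{1/k}\log r}=\frac2{\Gamma(1-1/k)\,r^{1/k}\log r}.\qedhere
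\]
\end{proof}

Since $\prod a_i\leq e^{kr}$, we obtain for large $g$
\begin{equation}\label{eq:lower}
|\chi(\cH)|\geq\Lambda^{-g}\,r!\geq\Lambda^{-g}\,n!\,(2g-2)!.
\end{equation}

\subsection{The contribution of automorphisms}

\begin{lemma}\label{lem:error}
Let $E$ be the sum of $|w(\bs)|$ over all $\sigma\in\Aut(m)$ and all sectors of $\sigma$ with $d\geq2$. Then $E\leq\Lambda^g\,n!\,(g+1)!$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:finite} throughout. It gives $r'\leq4r$ and $d^{r'+3}\leq e^{4dr'}\leq\Lambda^g$. There are polynomially many triples $(d,h,q)$, and each allows at most $d^{q+1}\leq d^{r'+3}$ choices of $(j,c)$. So each $\sigma$ has at most $\Lambda^g$ sectors with $d\geq2$.

We have $|\cS(z)|\leq e^{|z|/2}$ everywhere, and $|\cS(z)|\geq1/2$ for $|z|\leq1$. The numbers $A_i\ell_i$ are positive with sum $kdr'$. Cauchy's estimate on $|z|=1/(kd)$ thus bounds each coefficient $[z^{2h}]$ in $w(\bs)$ by
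\[
(kd)^{2h}\,e^{r'/2}\,2^{r'+2}\leq\Lambda^g,
\]
because $2h\leq r'+1$. There are at most $d$ values of $b$. Finally,
\[
\frac{(r'-1)!}{(q-p)!}\leq\frac{(2h+q)!}{(q-p)!}\leq3^{r'+2}\,(2h)!\,p!\leq\Lambda^g\,(g+1)!\,p!.
\]
Hence $E\leq\Lambda^g(g+1)!\sum_{\sigma\in S_n}p!\,\ell_1\cdots\ell_p$. The last sum counts permutations with an ordering of the cycles and a first element in each cycle. Such an object is an ordering of $\{1,\dots,n\}$ cut into consecutive blocks, so the sum is $2^{n-1}n!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
By Theorem \ref{thm:1}, the left side is
\[
\frac1{|G|}\sum_{\sigma\in G}\overline{\tr(\sigma\,|\,W)}\sum_\bs w(\bs)\tr_V(\bs).
\]
The only sector with $d=1$ belongs to $\sigma=1$, and it contributes $\dim V\dim W\,\chi(\cH)/|G|$. All characters are evaluated at elements of finite order, so the other terms add up to at most $\dim V\dim W\,E/|G|$ in absolute value. By \eqref{eq:lower} and Lemma \ref{lem:error}, $E/|\chi(\cH)|\leq\Lambda^g/g!$. Taking $V$ and $W$ trivial and using Proposition \ref{prop:asym} gives \eqref{eq:asym}.
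\end{proof}

\subsection{Betti numbers}

Since all $a_i$ are positive, a point of $\cH$ is a compact flat surface up to scale, with cone angles $2\pi a_i/k$ at the $x_i$ and rotational holonomy in the $k$-th roots of unity. Such a surface has a unique \emph{Delaunay decomposition} \cite{MS,BS}. This is the cell decomposition with vertices $x_i$ whose faces are convex polygons inscribed in circles, and which satisfies the following condition at each edge. When the two adjacent faces are laid out in the plane, the vertices of one face that are not on the edge lie strictly outside the circle of the other. There are at most $3r$ edges, and each edge persists under small deformations.

\begin{proposition}\label{prop:upper}
For $g\geq1$, we have $\dim H^*_c(\cH/G,\mathbb Q)\leq\Lambda^g\,(2g)!\,n!/|G|$.
\end{proposition}

\begin{proof}
Define the \emph{type} of a point of $\cH/G$ as the ribbon graph of its Delaunay decomposition, with the labelling of the vertices taken modulo $G$. The locus with at most $N$ edges is closed, and the type is locally constant on the locus with exactly $N$ edges. By the long exact sequences of $H_c^*$, it suffices to bound the number of types and the cohomology of the locus of each type.

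We first count ribbon graphs of genus $g$ with $n$ vertices and $N\leq3r$ edges. Deleting the edges of a spanning tree of the dual graph leaves a ribbon graph with one face. The deleted edges are non-crossing chords of this face, so they are encoded by a word of length $2N$ in three letters. The graph with one face consists of a plane spanning tree and $2g$ further edges. It is encoded by a word of length $2(n-1+2g)$ in three letters, read around the tree, and a pairing of $4g$ half-edges. There are $(4g-1)!!\leq4^g(2g)!$ pairings. Hence there are at most $\Lambda^g(2g)!\,n!/|G|$ types.

Now fix a type and a labelled ribbon graph representing it. There are at most $k^{3r}$ possible holonomy characters. Represent each of them by $k$-th roots of unity describing the gluing along the edges. A surface with this graph and holonomy is given by the complex side vectors of its faces, one of which is normalized to $1$. They are subject to the following conditions:
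\begin{itemize}
\item the linear equations saying that faces close up and paired sides match;
\item in a fan triangulation of each face, all triangles are positively oriented, and the four vertices of any two adjacent triangles are concyclic;
\item one strict in-circle inequality for each edge.
\end{itemize}
These are $O(r)$ equations and strict inequalities of degree at most $4$ in $O(r)$ real variables. Call the solution set $Z$. The cone angles lie in $\frac{2\pi}k\Z$, so they are locally constant on $Z$. The locus of the given type is therefore the quotient, by a finite group, of a disjoint union of components of the sets $Z$. It remains to show that $\dim H^*_c(Z,\mathbb Q)\leq\Lambda^g$.

Replace each inequality $Q>0$ by the equation $y_Q^2\,Q=1$ in a new variable $y_Q$. Then $Z$ is homeomorphic to a union of components of a set $Y=\{f=0\}\subset\mathbb R^M$. Here $M=O(r)$, the polynomial $f$ is a sum of squares of degree at most $12$, and $0\notin Y$. The zero set of the polynomial $|x|^{26}f(x/|x|^2)$ is the one-point compactification of $Y$. By Milnor's theorem \cite{Mil}, a subset of $\mathbb R^M$ defined by equations of degree at most $\delta$ has total Betti number at most $\delta(2\delta-1)^{M-1}$. Taking $\delta=26$ finishes the proof.
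\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
The upper bound follows from Proposition \ref{prop:upper}, Poincar\'e duality and $(2g)!\,n!\leq(r+2)!$. By Theorem \ref{thm:2} and \eqref{eq:lower}, $|\mathsf e(\cH/G)|\geq\Lambda^{-g}r!/|G|$ for large $g$. The sign in \eqref{eq:asym} gives the lower bound in the stated parity.

The number $n!/|\Aut(m)|$ counts the reorderings of $(a_1,\dots,a_n)$. These are compositions of $kr$, so there are at most $2^{kr}$ of them. Together with $(2g-2)!\leq r!/n!\leq2^r(2g-2)!$, this gives the statement for $G=\Aut(m)$.

Finally, $\dim\cH\leq r$, and there are at most $\Lambda^g$ monomials of degree at most $r$ in $\psi_1,\dots,\psi_n,\kappa_1,\kappa_2,\dots$. Since $r!/|G|\geq(2g-2)!$, the last statement follows.
\end{proof}

\begin{remark}\label{rem:primitive}
Let $k\geq2$ and $b\,|\gcd(k,m_1,\dots,m_n)$. The $b$-th powers form the substack $\cH^{k/b}_g(m/b)$. It is open and closed in $\cH^k_g(m)$, because the order of a $b$-torsion line bundle is locally constant in families. The trace of $\sigma$ on the primitive locus is therefore the sum over $b$ of $\mu(b)$ times the trace on $\cH^{k/b}_g(m/b)$, which is given by Theorem \ref{thm:1}. If $m$ is moderate, then so is $m/b$ for $(k/b,P)$. Dividing $k$ and $m$ by $b$ multiplies $k^r/\prod a_i$ by $b^{2-2g}$, so by \eqref{eq:asym} the terms with $b>1$ are exponentially smaller than the term $b=1$. Hence Theorems \ref{thm:2} and \ref{thm:3} also hold with $\cH$ replaced by its primitive locus.
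\end{remark}

\end{document}
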